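\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\head}[1]{\bigskip\bigskip\noindent{\bf #1}\par\nobreak\bigskip\noindent}
\newcommand{\stm}[2]{\par\bigskip\noindent{\bf #1} {\sl #2}\par\bigskip}
\newcommand{\pf}{\noindent{\bf Proof.} }

\begin{document}

\begin{center}
{\bf THE DICHOTOMY PROBLEM FOR RESTRICTION ALGEBRAS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\renewcommand{\thefootnote}{}\footnotetext{2020 Mathematics Subject Classification 46J10, 43A46, 43A45}}

\bigskip
\noindent{\bf Abstract} Katznelson's dichotomy problem asks whether the restriction $A(E)$ of the Fourier algebra of a locally compact abelian group to a closed set $E$ must either equal $C_0(E)$ or else admit only analytic operating functions. We show that the answer is yes in every discrete group, and no in every other group. We also show that, for a subset $\Lambda$ of a discrete group, the algebra $B(\Lambda)$ of restricted Fourier--Stieltjes transforms has spectral synthesis only when it equals $\ell^\infty(\Lambda)$. On the circle there is a compact set $E$ such that $A(E)\ne C(E)$, although $A(E)$ has spectral synthesis and every $C^2$ function operates on it.

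\head{Introduction}
How closely can a Banach function algebra resemble $C(X)$ without being equal to it? Feinstein and Somerset \cite{FS} met this question while studying the topology $\tau_r$ of \cite{So} on the space $Id(A)$ of closed ideals. They proved that, among uniform algebras, the Hausdorff property for $\tau_r$ characterizes spectral synthesis, and they asked whether spectral synthesis forces such an algebra to be $C(X)$. With Kaniuth they went on to group algebras \cite{FKS}. For the quotients of commutative group algebras the central question of this kind is the dichotomy problem, and our aim is to solve it.

Let $E$ be a closed subset of a locally compact abelian group $H$. Write $A(E)$ for the algebra of restrictions to $E$ of the Fourier algebra $A(H)$, with the quotient norm. If $A(E)=C_0(E)$ then $E$ is a {\sl Helson set}, or a {\sl Sidon set} when $H$ is discrete. A function $\Phi:(-1,1)\to\mathbb C$ {\sl operates} on $A(E)$ if $\Phi\circ f\in A(E)$ for every $f\in A(E)$ with values in $(-1,1)$. If every such $\Phi$ is real-analytic near $0$ then $E$ is a {\sl set of analyticity}. Infinite groups are themselves sets of analyticity, by the theorem of Helson, Kahane, Katznelson and Rudin \cite{HKKR}. The dichotomy conjecture, which dates from the 1960s, asserts that every closed set is either a Helson set or a set of analyticity; see \cite{Ka}, \cite{GM}.

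Katznelson and Malliavin \cite{KM} verified the conjecture for a class of random sets. Zafran \cite{Za} disproved its analogue for homogeneous Banach algebras on the circle, and Pisier \cite{P1} found a second example, but these examples were not restriction algebras. The closest earlier result is due to Bourgain \cite{Bo}, who proved the dichotomy for the tensor algebra of two discrete spaces; this amounts to the case of subsets of a product of two independent sets. To our knowledge the conjecture has remained open both in $\mathbb Z$ and in $\T$.

The two cases turn out to have opposite answers. For compact $E$ put
$$N_E(r)=\sup\{\|e^{if}\|_{A(E)}: f\hbox{ real},\ \|f\|_{A(E)}\le r\},$$
and for general $E$ take the supremum over the compact subsets. In Section 1 we prove that every non-Sidon subset $\Lambda$ of a discrete abelian group satisfies $N_\Lambda(r)\ge e^{cr}$, with an absolute constant $c>0$, and is a set of analyticity (Theorem 1.6). The same estimate answers the question of Feinstein and Somerset for the algebras $B(\Lambda)$: only the trivial ones have spectral synthesis (Theorem 1.7). In Section 2 we construct, in every non-discrete group, a compact non-Helson set $E$ with $N_E(r)\le C(1+r)$ (Theorem 2.3).

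Here a unital Banach function algebra has {\sl spectral synthesis} if every element vanishing on a closed subset of the maximal ideal space is a limit of elements vanishing near that subset. The letters $C$ and $c$ stand for positive absolute constants, which may change from line to line, and Haar measures of compact groups have mass $1$.

We begin with an observation which shows that the linear growth in Section 2 is the slowest possible.

\stm{Lemma 0.1}{If $E$ is compact and $N_E(r)<r$ for some $r$, then $E$ is a Helson set.}

\pf Put $q=r/N_E(r)>1$ and $h(t)=q\sin t$. Composition with $h$ preserves the set $B$ of real functions of norm at most $r$ in $A(E)$. By the Koenigs--Poincar\'e linearization theorem, the iterates $h^{\circ k}(t/q^k)$ converge locally uniformly to an analytic function $\phi$ with $\phi(0)=0$ and $\phi'(0)=1$. So $\phi\circ f$ lies in the uniform closure of $B$ for every real $f\in A(E)$, and hence for every real $f\in C(E)$. As $\phi$ is invertible near $0$, this closure is a neighbourhood of $0$ among the real continuous functions. Successive approximation gives $A(E)=C(E)$. Q.E.D.

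\head{1. Discrete groups}
This section contains the proof of the dichotomy for a discrete abelian group $\Gamma$. We produce a trigonometric polynomial with small supremum norm whose coefficients depend on the values of the characters at only a few random points. The supremum norm is controlled by an exponential moment, which we treat as the partition function of a ferromagnet.

We regard the elements of $\Gamma$ as characters of its compact dual $G$. For finite $F\subseteq\Gamma$ and $\nu:F\to\mathbb C$ write
$$\hat\nu=\sum_{\gamma\in F}\nu(\gamma)\gamma,\qquad \F(\nu)=\log\int_G\exp(\Re\hat\nu(y))\,dy.$$
The norm of $g$ in $A(F)$ is the least constant such that
\begin{equation}\label{dual}
\Big|\sum_{\gamma\in F}\nu(\gamma)g(\gamma)\Big|\le\|g\|_{A(F)}\|\hat\nu\|_\infty\quad\hbox{for all }\nu.
\end{equation}
In particular $\gamma\mapsto\gamma(x)$ has norm $1$ for each $x\in G$. A set $\Lambda$ is Sidon exactly when these norms, for finite $F\subseteq\Lambda$, are uniformly equivalent to the supremum norms.

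We use two theorems about Sidon sets. Drury \cite{Dr} proved that a finite union of Sidon sets is Sidon. Pisier \cite{P2}, \cite{P3} proved that $\Lambda$ is Sidon if there is an $\alpha>0$ with the following property: for each finite $A\subseteq\Lambda$, the group $G$ contains at least $2^{\alpha|A|}$ points whose mutual distances, in the pseudometric $\max_{\gamma\in A}|\gamma(x)-\gamma(y)|$, are at least $\alpha$.

The first lemma is Ginibre's inequality \cite{Gi}. We include a proof which covers all compact abelian groups.

\stm{Lemma 1.1}{For any $\chi_1,\dots,\chi_k\in\Gamma$ and any choice of signs,
$$\int_G\int_G\prod_{i=1}^k\big(\Re\chi_i(y)\pm\Re\chi_i(y')\big)\,dy\,dy'\ge0.$$}

\pf Let $K\subseteq\T^k$ be the image of $G$ under $(\chi_1,\dots,\chi_k)$, and let $K'=\{\alpha\in\T^k:\alpha^2\in K\}$. The homomorphism $(\alpha,\beta)\mapsto(\alpha\bar\beta,\alpha\beta)$ maps the compact group $\{(\alpha,\beta)\in K'\times K':\alpha\bar\beta\in K\}$ onto $K\times K$, so it preserves Haar measure. In these variables the $i$th factor is $2\Re\alpha_i\Re\beta_i$ or $2\Im\alpha_i\Im\beta_i$. Thus the integrand is $2^kp(\alpha)p(\beta)$ with $p$ real. Conditionally on their common coset of $K$, the variables $\alpha$ and $\beta$ are independent and identically distributed, so the integral is an average of squares. Q.E.D.

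\bigskip
For $J:F\to[0,\infty)$ and $\chi\in\Gamma$ put
$$m_\chi(J)=e^{-\F(J)}\int_G\Re\chi\,\exp(\Re\hat J)\,dy.$$
Thus $\partial\F/\partial J(\gamma)=m_\gamma$. A {\sl $p$-random subset} of $F$ contains each point independently with probability $p$. Part (b) below is a comparison of the kind used for dilute ferromagnets in \cite{ACCN}.

\stm{Lemma 1.2}{{\rm(a)} $m_\chi(J)$ is a non-decreasing function of each $J(\gamma)$.

{\rm(b)} If $0<\lambda\le1/3$, $A\subseteq F$, and $S$ is a $3\lambda$-random subset of $F$, then $m_\chi(\lambda1_A)\le\E\,m_\chi(1_{S\cap A})$.}

\pf Fix all the values of $J$ except $s=J(\gamma)$, and write $g(s)=m_\chi(J)$ and $Z(s)=e^{\F(J)}$. Then
$$Z(s)^2g'(s)=\frac12\iint\big(\Re\chi(y)-\Re\chi(y')\big)\big(\Re\gamma(y)-\Re\gamma(y')\big)e^{\Re\hat J(y)+\Re\hat J(y')}\,dy\,dy'.$$
By Lemma 1.1 the right side is a power series in the values of $J$ with non-negative coefficients. It is therefore non-negative, which proves (a), and non-decreasing in $s$.

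Since $e^{-s}Z(s)$ is non-increasing, $e^{2s}g'(s)$ is non-decreasing. In other words, $g$ is a convex function of $1-e^{-2s}$. As $(1-e^{-2\lambda})/(1-e^{-2})\le3\lambda$, we obtain
$$g(\lambda)\le(1-3\lambda)g(0)+3\lambda g(1).$$
Applying this to the points of $A$ in turn gives (b). Q.E.D.

\bigskip
Now let $\Lambda\subseteq\Gamma$ be a non-Sidon set. Until the end of the proof of Theorem 1.5 we replace $G$ by $G\times\T$, and each $\gamma\in\Lambda$ by the character $(x,z)\mapsto z\gamma(x)$. This changes none of the norms $\|\hat\nu\|_\infty$, and hence none of the algebras $A(F)$. It ensures that $\|\hat\nu\|_\infty=\max\Re\hat\nu$. It also ensures that, for $\gamma,\gamma'\in\Lambda$ and Haar distributed $x$, the variable $\gamma(x)$ is uniform on $\T$ and independent of $(\gamma'\bar\gamma)(x)$.

For finite $A\subseteq\Lambda$ define
$$\Psi(A)=-\log\int_G\exp\Big(-\sum_{\gamma\in A}(1-\Re\gamma(y))\Big)\,dy.$$
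This increases with $A$, and exceeds $1/2$ on singletons. Fix $0<\delta<1/2$. If $\Psi(A)>\delta|A|$, then the set where $\max_{\gamma\in A}|\gamma-1|<\sqrt\delta$ has measure at most $e^{-\delta|A|/2}$, so a maximal $\sqrt\delta$-separated set has at least $e^{\delta|A|/2}$ points. By Pisier's theorem this cannot happen for every non-empty $A$.

Choose, then, a minimal non-empty finite set $F\subseteq\Lambda$ with $\Psi(F)\le\delta|F|$, and put $n=|F|$. We have $n\ge2$ and $\Psi(F)\ge\delta(n-1)$, so
\begin{equation}\label{F}
\Psi(F)\le\delta n,\qquad \Psi(A)\ge\delta|A|/2\quad(A\subseteq F).
\end{equation}
The next lemma is akin to Chang's bound for large spectra \cite{Ch}. The point is that the threshold $\delta^2$ costs only a logarithm.

\stm{Lemma 1.3}{For each $S\subseteq F$, the set $A=\{\gamma\in F:m_\gamma(1_S)\ge\delta^2\}$ has at most $C\delta^{-1}|S|\log(1/\delta)$ elements.}

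\pf Let $\rho$ be the probability density on $G$ proportional to $\exp(\sum_{\gamma\in S}\Re\gamma)$. It is even, so $\int\gamma\rho=m_\gamma(1_S)$. Put $L=\lceil8\delta^{-5}\rceil$. Choose $z=(z_1,\dots,z_L)$ with independent coordinates of density $\rho$. Given $z$, choose $y\in G$ with density
$$W(z)^{-1}\prod_{i=1}^L\rho(z_i+y),$$
where $W(z)$ is the normalizing factor. Write $z+y=(z_i+y)_i$. Since $W(z+y)=W(z)$, the joint density is invariant under $(z,y)\mapsto(z+y,-y)$. Hence $z+y$ has the same distribution as $z$.

Let $\gamma\in A$ and $m=m_\gamma(1_S)$. The variable $T(z)=L^{-1}\sum_i\gamma(z_i)$ has mean $m$ and variance at most $1/L$, and
$$m(\gamma(y)-1)=\gamma(y)(m-T(z))+(T(z+y)-m).$$
It follows that $\E(1-\Re\gamma(y))=\frac12\E|\gamma(y)-1|^2\le2/(Lm^2)\le\delta/4$.

Next we bound the density of $y$. Given $z$, its logarithm is a constant plus $\sum_{\gamma\in S}\Re(w_\gamma\gamma(y))$, where $|w_\gamma|\le L$. This changes by at most $|S|$ under translation by an element of
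$$B=\{x\in G:|\gamma(x)-1|\le1/L\ (\gamma\in S)\}.$$
Dividing $\T$ into $7L$ equal arcs and using the pigeonhole principle, we see that $B$ has measure at least $(7L)^{-|S|}$. So the conditional density of $y$, and hence its unconditional density, is at most $(7eL)^{|S|}$. By Jensen's inequality,
$$e^{-\Psi(A)}\ge(7eL)^{-|S|}\,\E\exp\Big(-\sum_{\gamma\in A}(1-\Re\gamma(y))\Big)\ge(7eL)^{-|S|}e^{-\delta|A|/4}.$$
Comparison with (\ref{F}) gives $\delta|A|/4\le|S|\log(7eL)$. Q.E.D.

\bigskip
Let $d$ be the least integer with $(3/4)^d\le\delta^2$, so that $d\le7\log(1/\delta)+1$. Let $x_1,\dots,x_d$ be independent Haar distributed points of $G$. They divide $F$ into at most $2^d$ {\sl cells}, according to which of the inequalities $\Im\gamma(x_j)\ge0$ hold.

Suppose that $\gamma\ne\gamma'$. Given that $(\gamma'\bar\gamma)(x_j)=e^{i\theta}$, with $|\theta|\le\pi$, the point $x_j$ separates $\gamma$ from $\gamma'$ with probability $|\theta|/\pi\ge(1-\cos\theta)/\pi$. The last expression has mean $1/\pi>1/4$. Thus {\sl two distinct points of $F$ lie in the same cell with probability at most $\delta^2$}. This is all that we need to know about the cells. We exploit it through the Fourier--Walsh expansion, as in the study of noise sensitivity \cite{BKS}.

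\stm{Lemma 1.4}{There is a non-random set $F'\subseteq F$, with $|F'|\ge n/2$, such that
$$\E\sum_{{\rm cells}\ A}\F(\delta^21_{A\cap F'})\le C\delta^4n\log^2(1/\delta).$$}

\pf Let $S$ be a $3\delta^2$-random subset of $F$, independent of the $x_j$. For $\gamma\in F$ let $I_\gamma(S)$ be the indicator of the event $m_\gamma(1_{S\setminus\{\gamma\}})\ge\delta^2$, and put $h_\gamma=\E I_\gamma(S)$. By Lemma 1.2(a) and Lemma 1.3, $\sum_\gamma h_\gamma\le C\delta n\log(1/\delta)$. So, after doubling $C$, we have $h_\gamma\le C\delta\log(1/\delta)$ on a set $F'$ of at least $n/2$ points.

Fix $\gamma\in F'$. Expand $I_\gamma=\sum_Ta_Te_T$, where $T$ runs through the subsets of $F\setminus\{\gamma\}$ and $e_T$ is the product, over $\gamma'\in T$, of the centred and normalized indicators of the events $\gamma'\in S$. The $e_T$ are orthonormal, $a_\emptyset=h_\gamma$, and $\sum a_T^2\le1$.

Let $A\subseteq F$ be fixed. The function $I_\gamma$ is increasing, so if $I_\gamma(S\cap A)=1$ then $\E(I_\gamma(S)\mid S\cap A)=1$. Therefore
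$$\E I_\gamma(S\cap A)\le\E\big[\E(I_\gamma(S)\mid S\cap A)^2\big]=\sum_{T\subseteq A}a_T^2.$$
Now take for $A$ the cell $A_\gamma$ containing $\gamma$. Each non-empty $T$ is contained in $A_\gamma$ with probability at most $\delta^2$, so
$$\E I_\gamma(S\cap A_\gamma)\le h_\gamma^2+\delta^2.$$
The derivative $\partial m_\gamma/\partial J(\gamma)$ is a variance of $\Re\gamma$, and is at most $1$. Hence Lemma 1.2(b) gives
$$\E\,m_\gamma(\delta^21_{A_\gamma})\le\delta^2+\E\,m_\gamma(1_{(S\cap A_\gamma)\setminus\{\gamma\}})\le2\delta^2+\E I_\gamma(S\cap A_\gamma)\le C\delta^2\log^2(1/\delta).$$
Finally, for each cell $A$, Lemma 1.2(a) shows that
$$\F(\delta^21_{A\cap F'})=\int_0^{\delta^2}\sum_{\gamma\in A\cap F'}m_\gamma(s1_{A\cap F'})\,ds\le\delta^2\sum_{\gamma\in A\cap F'}m_\gamma(\delta^21_A).$$
Sum over the cells and take expectations. Q.E.D.

\stm{Theorem 1.5}{There are absolute constants $C_1,\delta_1>0$ with the following property. If $\Lambda\subseteq\Gamma$ is not Sidon and $0<\delta<\delta_1$, then there are a finite set $F\subseteq\Lambda$ and a real function $f$ on $F$, with $\|f\|_{A(F)}\le C_1\log(1/\delta)$, such that
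$$\|g\|_{A(F)}\ge\delta^{-1/4}\quad\hbox{whenever}\quad\max_F|g-e^{if}|\le\delta.$$}

\pf We keep the notation above, and need two facts about $\F$. First, let $\nu,\nu'$ be functions on $F$, and put $\nu'_x(\gamma)=\gamma(x)\nu'(\gamma)$. If $x$ and $y$ are independent and Haar distributed then so are $y$ and $x+y$. Jensen's inequality therefore gives
\begin{equation}\label{sub}
\int_G\F(\nu+\nu'_x)\,dx\le\log\iint e^{\Re\hat\nu(y)+\Re\hat\nu'(x+y)}\,dy\,dx=\F(\nu)+\F(\nu').
\end{equation}
(A similar use of exponential moments occurs in \cite{JKZ}.) Secondly, let $\Re\hat\nu$ attain its maximum at $y_0$. Since $|\nu(\gamma)|\,|1-\gamma(y)|\le\frac12|\nu(\gamma)|^2+1-\Re\gamma(y)$, we have
$$\Re\hat\nu(y_0+y)\ge\|\hat\nu\|_\infty-\tfrac12\|\nu\|_2^2-\sum_{\gamma\in F}(1-\Re\gamma(y)).$$
Exponentiating and integrating, we get
\begin{equation}\label{sup}
\|\hat\nu\|_\infty\le\Psi(F)+\F(\nu)+\tfrac12\|\nu\|_2^2.
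\end{equation}

Define $\kappa$ on $\T^2$ by $\kappa(z,w)=1$ if $\Im z\ge0$, and $\kappa(z,w)=w$ otherwise. Put $q=2^{30}$, and choose the integer $s$ so that $q^s\le\delta^{-3}<q^{s+1}$. Take further independent Haar distributed points $x'_j$ $(j\le d)$ and $z_{ik}$ $(i\le s,\ k\le q)$, and set
$$\nu_0(\gamma)=\delta^21_{F'}(\gamma)\prod_{j=1}^d\kappa(\gamma(x_j),\gamma(x'_j)),\qquad
\nu(\gamma)=\nu_0(\gamma)\prod_{i=1}^s\Big(\sum_{k=1}^q\gamma(z_{ik})\Big).$$
Fix the $x_j$, and apply (\ref{sub}) to the variables $x'_d,\dots,x'_1$ in succession. Each application splits the function into its restrictions to two complementary sets. At the end we are left with the cells, so
$$\E\F(\nu_0)\le\E\sum_{{\rm cells}\ A}\F(\delta^21_{A\cap F'}).$$
By (\ref{sub}) and translation invariance, each of the remaining $s$ factors multiplies the expectation of $\F$ by at most $q$. Also $\E|\nu(\gamma)|^2\le\delta^4q^s\le\delta$. Thus (\ref{F}), (\ref{sup}) and Lemma 1.4 give
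\begin{equation}\label{upper}
\E\|\hat\nu\|_\infty\le C\delta n\log^2(1/\delta),\qquad\E\|\nu\|_1\le\delta^{1/2}n.
\end{equation}

The function $w_1+\dots+w_q$ on $\T^q$ has second absolute moment $q$ and fourth absolute moment at most $2q^2$, so its $L^1$-norm is at least $\sqrt{q/2}$. By approximating arguments in measure, we can therefore fix, once and for all, real trigonometric polynomials $\phi$ on $\T^2$ and $\psi$ on $\T^q$ such that
$$\Big|\int_{\T^2}\kappa e^{i\phi}\Big|\ge e^{-1/100},\qquad\Big|\int_{\T^q}(w_1+\dots+w_q)e^{i\psi}\Big|\ge\sqrt q/2.$$
Set
$$f(\gamma)=\sum_{j=1}^d\phi(\gamma(x_j),\gamma(x'_j))+\sum_{i=1}^s\psi(\gamma(z_{i1}),\dots,\gamma(z_{iq})).$$
Each monomial here has the form $\gamma\mapsto\gamma(x)$, so $\|f\|_{A(F)}\le C(d+s)\le C_1\log(1/\delta)$. For fixed $\gamma$, its values at the random points are independent and uniform on $\T$. Since $e^{-d/100}\ge c\delta^{0.07}$, $q^{s/2}\ge c\delta^{-3/2}$ and $2^{-s}\ge\delta^{0.1}$, it follows that
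$$\Big|\E\sum_{\gamma\in F}\nu(\gamma)e^{if(\gamma)}\Big|\ge\delta^2|F'|e^{-d/100}(\sqrt q/2)^s\ge c\delta^{0.67}n.$$
Comparing this with (\ref{upper}), we see that for small $\delta$ some choice of the random points satisfies
$$\Big|\sum_{\gamma\in F}\nu(\gamma)e^{if(\gamma)}\Big|>\delta^{-1/4}\|\hat\nu\|_\infty+\delta\|\nu\|_1.$$
The conclusion now follows from (\ref{dual}). Q.E.D.

\bigskip
The passage from exponential growth to analyticity follows the method of \cite{HKKR}.

\stm{Theorem 1.6}{Every subset $\Lambda$ of a discrete abelian group is either a Sidon set or a set of analyticity. If it is not Sidon then $N_\Lambda(r)\ge e^{cr}$ for all $r>0$, where $c>0$ is an absolute constant.}

\pf Suppose that $\Lambda$ is not Sidon. Theorem 1.5 gives $N_\Lambda(r)\ge e^{r/(4C_1)}$ for large $r$. Since $N_\Lambda(kr)\le N_\Lambda(r)^k$ for $k\in\mathbb N$, the same holds for all $r$.

Let $\Phi$ operate on $A(\Lambda)$. We claim that there are $\epsilon\in(0,1)$, $M<\infty$ and a finite set $Q$ such that
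\begin{equation}\label{bdd}
\|\Phi\circ f\|_{A(F)}\le M\qquad(F\subseteq\Lambda\setminus Q\hbox{ finite},\ f\hbox{ real},\ \|f\|_{A(F)}\le\epsilon).
\end{equation}
Any real $f$ on $F$ has a real, finitely supported extension in $A(\Lambda)$ of norm at most $2\|f\|_{A(F)}$. Making this extension zero on $Q$ multiplies its norm by at most $1+|Q|$. So if the claim failed, we could choose inductively disjoint finite sets $F_j$, and real functions $g_j$ supported in $F_j$, with $\|g_j\|_{A(\Lambda)}\le3^{-j}$ and $\|\Phi\circ g_j\|_{A(F_j)}\ge j$. Then $\Phi\circ\sum g_j$ would not belong to $A(\Lambda)$.

Next, $\Phi$ is continuous on $(-\epsilon,\epsilon)$. For suppose that $t_j\to a$ in this interval, with $|\Phi(t_j)-\Phi(a)|\ge\eta>0$. Given $B\subseteq F$, apply (\ref{bdd}) to $a+(t_j-a)1_B$, with $j$ large, to get $\|1_B\|_{A(F)}\le2M/\eta$. This makes $\Lambda\setminus Q$, and hence $\Lambda$, a Sidon set, which it is not.

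Let $c_k$ be the Fourier coefficients of the continuous periodic function $\Phi_1(t)=\Phi((\epsilon/3)\sin t)$. If $F$ is as in (\ref{bdd}), and $f$ is real with $\|f\|_{A(F)}\le1$, then $\|\sin(f+t)\|_{A(F)}\le e$ for all real $t$. Also
$$c_ke^{ikf}=\frac1{2\pi}\int_0^{2\pi}\Phi_1(f+t)e^{-ikt}\,dt.$$
Hence $|c_k|\le M/N_{\Lambda\setminus Q}(|k|)\le Me^{-c|k|}$. So $\Phi_1$ is analytic, and $\Phi$ is analytic near $0$. Q.E.D.

\bigskip
We return to spectral synthesis. For a measure $\mu$ on $G$ write $\hat\mu(\gamma)=\int\gamma\,d\mu$. The restrictions of these transforms to $\Lambda$ form a unital Banach function algebra $B(\Lambda)$, which equals $\ell^\infty(\Lambda)$ exactly when $\Lambda$ is Sidon. Its norm is the supremum of the norms of $A(F)$ over finite $F\subseteq\Lambda$, and its unit ball is compact under pointwise convergence.

\stm{Theorem 1.7}{For a non-empty subset $\Lambda$ of a discrete abelian group, the following are equivalent.

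{\rm(a)} $B(\Lambda)=\ell^\infty(\Lambda)$.

{\rm(b)} $B(\Lambda)$ has spectral synthesis.

{\rm(c)} $\Lambda$ is dense in the maximal ideal space of $B(\Lambda)$.

{\rm(d)} Every real-valued function in $B(\Lambda)$ has real spectrum.}

\pf Clearly (a) implies (b), and (c) implies (d). Suppose that (b) holds, and that a character $\varphi$ lies outside the closure of $\Lambda$. For each point of that closure there is an element whose Gelfand transform vanishes near the point, but not at $\varphi$. A finite product of these elements vanishes on $\Lambda$, but not at $\varphi$, which is absurd. So (b) implies (c).

Suppose now that (d) holds and that $\Lambda$ is not Sidon. Put $\epsilon=1/(100C_1)$. Let $K_M$ be the set of $g$ in the unit ball of $B(\Lambda)$ such that
$$\|e^{it\Re g}\|\le Me^{\epsilon|t|}\quad\hbox{and}\quad\|e^{it\Im g}\|\le Me^{\epsilon|t|}\qquad(t\in\mathbb R).$$
These sets are pointwise closed, and they cover the ball, by (d) and the spectral radius formula. By Baire's theorem some $K_M$ has an interior point relative to the ball. We may take this point to be a finite sum $\gamma\mapsto\sum_ic_i\gamma(x_i)$ with $\sum|c_i|=1$, because such sums, with repetitions allowed, are pointwise dense in the ball. So there is an open neighbourhood $U$ of $0$ in $G$ such that
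\begin{equation}\label{KM}
\gamma\mapsto\sum_ic_i\gamma(x_i)\hat\sigma_i(\gamma)\quad\hbox{belongs to }K_M
\end{equation}
for all probability measures $\sigma_i$ on $U$. Let $\sigma_0$ be the normalized restriction of Haar measure to $U$. Choose a finite set $Y$, containing the $x_i$, with $G=Y+U$.

Fix $\delta<\delta_1$, put $r=C_1\log(1/\delta)$, and let $\eta>0$. By Drury's theorem and the Riemann--Lebesgue lemma, there are a non-Sidon set $\Lambda'\subseteq\Lambda$ and numbers $\omega(y)\in\T$ such that
$$|\gamma(y)-\omega(y)|\le\eta,\qquad|\hat\sigma_0(\gamma)|\le\eta\qquad(\gamma\in\Lambda',\ y\in Y).$$
Choose signs so that $a=\sum\pm c_i\omega(x_i)$ has modulus at least $1/2$. Given a probability measure $\sigma$ on $U$, apply (\ref{KM}) with $\sigma_i=\sigma$ at the plus signs and $\sigma_i=\sigma_0$ at the minus signs, and then the other way round. This produces $g,g'\in K_M$ with
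\begin{equation}\label{sig}
|\hat\sigma-(g-g')/a|\le C\eta\quad\hbox{on }\Lambda'.
\end{equation}

Take $F\subseteq\Lambda'$ and $f$ from Theorem 1.5, and write $f=\hat\mu$ on $F$, with $\|\mu\|\le r$. Split $\mu$ into disjoint pieces carried by the sets $y+U$. Translate each piece by $-y$ and multiply it by $\omega(y)$. The result is a measure $\mu'$ on $U$, with $\|\mu'\|\le r$ and $|f-\hat\mu'|\le r\eta$ on $F$.

Decompose $\mu'$ into multiples of four probability measures and use (\ref{sig}). We find $g_1,\dots,g_8\in K_M$, and scalars with $\sum|b_k|\le8r$, such that $f'=\Re\sum b_kg_k$ is within $Cr\eta$ of $f$ on $F$. If $\eta$ was chosen small enough, Theorem 1.5 applies to $e^{if'}$ and yields
$$\delta^{-1/4}\le\|e^{if'}\|\le M^{16}e^{16\epsilon r}=M^{16}\delta^{-0.16}.$$
Since $M$ does not depend on $\delta$, this is false for small $\delta$. So (d) implies (a). Q.E.D.

\bigskip
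Thus the Wiener--Pitt phenomenon occurs on every non-Sidon set: some element of $B(\Lambda)$ is bounded away from zero without being invertible. By \cite[1.8]{FS2}, the conditions above are also equivalent to the Hausdorff property for Beckhoff's topology $\tau_\infty$ on $Id(B(\Lambda))$.

\head{2. Non-discrete groups}
This section contains the counterexamples. As in Cole's construction \cite{Co}, which is used in \cite{FS}, we force functions into the algebra one at a time, and the difficulty is to avoid ending up with all continuous functions. A small function $b$ is close to an average of characters on a set carrying most of a Riesz product $\prod(1+bv_j)$; related devices occur in Kaufman's construction of Helson sets \cite{Kau}. We run two Riesz products side by side. They become mutually singular, but remain hard to distinguish by means of a few characters.

Let $G$ be an infinite, compact, metrizable abelian group whose dual $\Gamma$ either has unbounded exponent or has prime exponent $p$. The main case is $G=\T$. We write $\Gamma$ multiplicatively. The letters $P$ and $\Delta$ denote finite symmetric subsets of $\Gamma$ containing $1$, and $P^k$ is the $k$-fold product set. Put
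$$[\chi_1,\dots,\chi_D]=\{\chi_1^{\epsilon_1}\cdots\chi_D^{\epsilon_D}:\epsilon_i\in\{-1,0,1\}\}.$$
By a {\sl polynomial} we mean a trigonometric polynomial on $G$, and its {\sl spectrum} is the set of characters which occur in it.

Fix an integer $M\ge1$. Put $L=3^M$ if $\Gamma$ has unbounded exponent, and $L=p$ otherwise. With $k_\ell=3^{M-\ell}L$, define the {\sl cost} of $P$ by
$$c_M(P)=\min_{0\le\ell\le M}\big(\ell+2\log_L|P^{k_\ell}|\big).$$
This is a substitute for the rank of the group generated by $P$. It is non-negative, and $c_M(\{1\})=0$. In both cases $|[\chi]^{k_\ell}|\le L^3$, so
\begin{equation}\label{cost}
c_M(P[\chi_1,\dots,\chi_D])\le c_M(P)+6D.
\end{equation}

Let $w_+,w_-$ be non-negative polynomials with integral $1$. Write $\E$ for integration over $(t,x)\in\{\pm1\}\times G$ against $\frac12w_t(x)\,dx$. For real $f$ put
$$I(f)=1-\E(t-f)^2=2\E(tf)-\E f^2.$$
This measures how well $f$ predicts the sign $t$, and it never exceeds $1$. We call the pair $(w_+,w_-)$ {\sl $M$-good} if
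$$I(f)\le c_M(P)/M$$
for every $P$ and every real polynomial $f$ with spectrum in $P$. Any pair with $w_+=w_-$ is $M$-good. A pair $(b_+,b_-)$ of real polynomials is {\sl $M$-admissible} if either

\medskip
(A) $b_+=b_-$ has spectrum in some set $[\chi_1,\dots,\chi_D]$, and $|b_\pm|\le1/(5\sqrt D)$; or

(B) $|b_\pm|\le1/(5\sqrt M)$.
\medskip

We say that a statement holds for all {\sl sufficiently remote} $u\in\Gamma$ if there is a finite set $\Delta'$ such that it holds whenever $u^i\notin\Delta'$ for $0<i<L$. Such characters $u$ exist. If the exponent is unbounded, this is because there are infinitely many $L!$-th powers; otherwise take $u$ outside the finite group generated by $\Delta'$. Finitely many conditions of this kind, even for different $M$, can be met at once.

Given $u$, put $v=u$ if $u^2=1$, and $v=\sqrt2\Re u$ otherwise. Thus $\|v\|_{A(G)}\le\sqrt2$, and $v^2$ is $1$ or $1+\Re u^2$. For all polynomials $g$ with spectrum in a prescribed finite set, and all sufficiently remote $u$,
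\begin{equation}\label{orth}
\int gv=0,\qquad\int gv^2=\int g.
\end{equation}
The estimate in the following lemma is modelled on the decay of information in a noisy channel; compare \cite{ES}.

\stm{Lemma 2.1}{Let $(w_+,w_-)$ be $M$-good and let $(b_+,b_-)$ be $M$-admissible. Then the pair $w'_t=w_t(1+b_tv)$ is $M$-good for all sufficiently remote $u$.}

\pf Let $\Delta$ contain the spectra of $w_tb_t^i$ for $0\le i\le3$ and $t=\pm1$. Put $R=3L^M+1$, and suppose that $u^i\notin\Delta^{5Rk_0}$ for $0<i<L$. Then (\ref{orth}) holds for spectra in $\Delta^{5Rk_0}$. In particular $\int w'_t=1$. Also $w'_t\ge w_t/2$. Write $\E'$ and $I'$ for the quantities associated with the new pair.

Let $f$ be a real polynomial with spectrum in $P$. We may assume that $c_M(P)<M$. Then the minimum defining $c_M(P)$ is attained at some $\ell<M$, and $|P|\le L^M$. So for some $j$ with $1\le j\le R$, the set $P\cup Pu\cup P\bar u$ misses $\Delta^{j+1}\setminus\Delta^j$. Let $f_0$ and $f_1$ be the parts of $f$ and of $fv$, respectively, with spectrum in $\Delta^j$. They are real, and
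\begin{equation}\label{gap}
\int fg=\int f_0g,\qquad\int fvg=\int f_1g\qquad\hbox{if $g$ has spectrum in }\Delta^{j+1}.
\end{equation}

Put $h=f_0+b_tf_1$, a function of $(t,x)$. From (\ref{orth}) and (\ref{gap}) we obtain
$$\E'(t-h)^2=\E(t-h)^2,\qquad\E'[(t-h)(f-h)]=\E[(t-h)(f+b_tfv-h)]=0,$$
and
$$2\E'(f-h)^2\ge\E(f-h)^2\ge2\E[(f-h)f_1v]-\E(f_1^2v^2)=\E f_1^2.$$
Hence
$$\E'(t-f)^2\ge\E(t-f_0-b_tf_1)^2+\tfrac12\E f_1^2.$$
Put $\alpha=1/(12D)$ in case (A), and $\alpha=1/(12M)$ in case (B), so that $b_t^2\le\alpha/2$. The identity
$$(a-z)^2+\frac{1-\alpha}\alpha z^2=(1-\alpha)a^2+\alpha(a-z/\alpha)^2,$$
with $a=t-f_0$ and $z=b_tf_1$, now gives
\begin{equation}\label{mix}
I'(f)\le(1-\alpha)I(f_0)+\alpha I(f_0+b_tf_1/\alpha).
\end{equation}
If $f_1=0$ this is at most $c_M(P)/M$, as required.

Otherwise, by symmetry, there is a $\xi\in P$ with $\xi\bar u\in\Delta^j$. Put $P_0=P^2\cap\Delta^{2j}$. This contains the spectrum of $f_0$. If $\pi\in P$ and $\pi\bar u\in\Delta^j$ then $\pi\bar\xi\in P_0$, so the spectrum of $f_1$ lies in $P_0[\xi\bar u]$.

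The $L$ sets $\xi^iP_0^{k_{\ell+1}}$, for $0\le i<L$, are disjoint. Indeed an overlap would put some $u^i$, with $0<i<L$, in $\Delta^{4jk_{\ell+1}+jL}\subseteq\Delta^{5Rk_0}$. These sets all lie in $P^{k_\ell}$, because $L+2k_{\ell+1}\le k_\ell$. So $|P_0^{k_{\ell+1}}|\le|P^{k_\ell}|/L$, and therefore
$$0\le c_M(P_0)\le c_M(P)-1.$$
In case (A), the polynomial $f_0+b_tf_1/\alpha$ has spectrum in $P_0[\xi\bar u,\chi_1,\dots,\chi_D]$. So (\ref{cost}) and (\ref{mix}) give
$$MI'(f)\le c_M(P)-1+6\alpha(D+1)\le c_M(P).$$
In case (B) we use $I\le1$ for the last term of (\ref{mix}), and get $MI'(f)\le c_M(P)-1+\alpha M\le c_M(P)$. Q.E.D.

\stm{Proposition 2.2}{Every neighbourhood of $0$ in $G$ contains a compact set $E$, with $0\in E$, having the following properties.

{\rm(a)} $E$ is not a Helson set.

{\rm(b)} Every compact subset of $E\setminus\{0\}$ is a Helson set.

{\rm(c)} If $b$ is a polynomial with spectrum in a set $[\chi_1,\dots,\chi_D]$, then $\|b\|_{A(E)}\le50\sqrt D\,\sup_G|b|$.}

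\pf Inside the given neighbourhood choose disjoint compact sets $U_1,U_2,\dots$, with non-empty interiors, which shrink to $0$ but do not contain it.

A {\sl task} assigns an $M$-admissible pair $(b^M_+,b^M_-)$ to every $M$. We use countably many tasks, of two kinds. Those of the first kind assign the same pair $(b,b)$ of type (A) to all $M$. Here, for each $\chi_1,\dots,\chi_D$, we let $b$ run through a countable dense subset of the permitted polynomials. Those of the second kind assign $(0,0)$ to every index except a single $M$. To that $M$ they assign either the constants $b_\pm=\pm1/(5\sqrt M)$, or a pair $(b,b)$, where $b$ runs through a countable, uniformly dense set of real polynomials bounded by $1/(5\sqrt M)$. List the tasks so that each occurs infinitely often, and let $b^M_{s,t}$ denote the polynomials of the $s$th entry.

We construct, for each $M$, a sequence of $M$-good pairs. At the start of stage $s$ we introduce the pair with index $M=s$. To do so, choose a real polynomial $g_M\le1_{U_M}$ and a non-negative polynomial $w$, with $\int w=1$ and $\int g_Mw\ge1-1/M$, and put $w^M_\pm=w$.

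Stage $s$ then consists of $T_s=4s^22^s$ steps. At each step we choose one character $u$, and multiply $w^M_t$ by $1+b^M_{s,t}v$ for all $M\le s$ and both $t$. By Lemma 2.1 we can do this so that every pair remains good. By (\ref{orth}) we can arrange two further things, for all these $M$ and $t$:

\medskip
(i) if $v'$ was chosen earlier in the same stage, then $(v'-b^M_{s,t})(v-b^M_{s,t})$ has integral zero against the new $w^M_t$;

(ii) the step does not alter the integrals against $w^M_t$ of $g_M$, or of the finitely many products already dealt with in (i).
\medskip

\noindent For (i), note that $(v-b)(1+bv)=(1-b^2)v+b(v^2-1)$.

For each $M$, let $(\mu^M_+,\mu^M_-)$ be a weak$^*$ cluster point of the resulting pairs of probability measures. Let $a_s$ be the average of the functions $v$ chosen at stage $s$, so that $\|a_s\|_{A(G)}\le\sqrt2$. Since $|v-b^M_{s,t}|\le2$, conditions (i) and (ii) give
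$$\mu^M_t(U_M)\ge1-1/M,\qquad\int|a_s-b^M_{s,t}|^2\,d\mu^M_t\le4/T_s\quad(s\ge M).$$
Define compact sets
$$E^M_t=\{x\in U_M:|a_s(x)-b^M_{s,t}(x)|\le1/s\hbox{ for all }s\ge M\},$$
and put $E^M=E^M_+\cup E^M_-$ and $E=\{0\}\cup\bigcup_ME^M$. Then $E$ is compact. By Chebyshev's inequality,
$$\mu^M_t(E^M_t)\ge1-1/M-\sum_{s\ge M}2^{-s}\ge1-2/M.$$

(a) The task with constants $\pm1/(5\sqrt M)$ shows that $E^M_+$ and $E^M_-$ are disjoint. Apply $M$-goodness to $f=a\Re(\omega\chi)$, where $a=\sqrt{6/M}$, $\omega\in\T$ and $\chi\in\Gamma$. As $c_M([\chi])\le6$, we find that all the Fourier coefficients of $\frac12(\mu^M_+-\mu^M_-)$ have modulus at most $\sqrt{6/M}$. Restricting each $\mu^M_t$ to $E^M_t$, we get a measure on $E$ of norm at least $1-2/M$, whose Fourier coefficients have modulus at most $\sqrt{6/M}+2/M$. Since $M$ is arbitrary, $E$ is not a Helson set.

(b) It is enough to consider $X_m=E^1\cup\dots\cup E^m$. Take a task of the second kind which assigns $(b,b)$ to some $M\le m$. Along its occurrences, $a_s$ tends uniformly to $b$ on $E^M$, and to $0$ on the rest of $X_m$. So for every measure $\sigma$ on $X_m$,
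$$\Big|\int_{E^M}b\,d\sigma\Big|\le\sqrt2\,\|\hat\sigma\|_\infty.$$
Taking the supremum over $b$, and summing over $M$, we see that $\|\sigma\|$ is bounded by $\|\hat\sigma\|_\infty$ times a constant depending only on $m$. So $X_m$ is a Helson set.

(c) Let $b$ belong to a task of the first kind. Along its occurrences $a_s\to b$ uniformly on $X_m$, and hence, by (b), in $A(X_m)$. Thus $\|b\|_{A(X_m)}\le\sqrt2$ for all $m$.

By \cite[2.6.3]{Ru} there is a $k\in A(G)$, equal to $1$ near $0$, with $\|k\|\le2$ and $\|k(b-b(0))\|\le1/10$. On $E$ the function $1-k$ vanishes outside some $X_m$, so $\|(1-k)b\|_{A(E)}\le3\sqrt2$. Hence
$$\|b\|_{A(E)}\le2|b(0)|+1/10+3\sqrt2\le5.$$
Now (c) follows by density, scaling, and separation of real and imaginary parts. Q.E.D.

\stm{Theorem 2.3}{Every non-discrete locally compact abelian group contains a compact set $E$ such that $A(E)\ne C(E)$ and
$$\|e^{if}\|_{A(E)}\le C(1+\|f\|_{A(E)})\qquad(f\in A(E)\hbox{ real}).$$
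Every $C^2$ function operates on $A(E)$, so $E$ is neither a Helson set nor a set of analyticity. Moreover $A(E)$ has spectral synthesis.}

\pf By the structure theorem, the group has a closed subgroup which is either a copy of $\mathbb R$ or infinite and compact. Restriction algebras may be computed in any closed subgroup containing the set \cite[2.7.4]{Ru}. For $\mathbb R$ it suffices to find an example in a short arc of $\T$, since $A(\mathbb R)$ and $A(\T)$ agree locally \cite[2.7.6]{Ru}. In the compact case the dual group has a countably infinite quotient. If this has bounded exponent, then it has a further infinite quotient of prime exponent. So we may work in a group $G$ of the kind considered above, and take $E$ from Proposition 2.2.

Let $f$ be a real polynomial with $\|f\|_{A(G)}\le r$, where $r\ge2$, and put $D=\lceil r^2\rceil$. Then $f/r$ is a convex combination of functions $\Re(\omega\chi)$, with $\omega\in\T$ and $\chi\in\Gamma$. So $(1+if/D)^D$ is a convex combination of products
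$$\prod_{j=1}^D\Big(1+\frac{ir}D\Re(\omega_j\chi_j)\Big).$$
Each product has spectrum in $[\chi_1,\dots,\chi_D]$, and modulus at most $(1+r^2/D^2)^{D/2}\le e^{1/2}$. By Proposition 2.2(c), $\|(1+if/D)^D\|_{A(E)}\le50e^{1/2}\sqrt D$. The power series for the logarithm shows that
$$\|if-D\log(1+if/D)\|_{A(G)}\le r^2/D\le1.$$
Hence $\|e^{if}\|_{A(E)}\le50e^{3/2}\sqrt D\le Cr$. The stated estimate follows by lifting to $A(G)$ and approximating.

Let $\Phi$ be of class $C^2$, and let $f\in A(E)$ take values in $(-1,1)$. The range of $f$ is compact, so we may suppose that $\Phi$ has compact support. Then $\Phi(x)=\int e^{itx}\theta(t)\,dt$ with $(1+t^2)\theta\in L^2(\mathbb R)$, whence $(1+|t|)\theta\in L^1(\mathbb R)$. So the integral $\Phi\circ f=\int e^{itf}\theta(t)\,dt$ converges in $A(E)$.

It remains to prove synthesis. Let $V$ be a neighbourhood of $0$. By Proposition 2.2(b) and the regularity of $A(G)$, every continuous function on $E$ which vanishes on $V$ belongs to $A(E)$, and on these functions the norm is equivalent to the supremum norm.

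Let $f\in A(E)$ vanish on a closed set $X\subseteq E$. Choose $k\in A(E)$ equal to $1$ near $0$. If $0\notin X$, take $k$ to vanish near $X$. If $0\in X$, take $\|kf\|$ as small as we please, using \cite[2.6.3]{Ru}. By truncation, $(1-k)f$ is a uniform limit of continuous functions which vanish near $X$ and on a fixed neighbourhood of $0$. It is therefore their limit in $A(E)$. In both cases $f$ can be approximated in $A(E)$ by functions vanishing near $X$. Q.E.D.

\bigskip
In particular, $\tau_r$ is Hausdorff on $Id(A(E))$, by \cite[3.1]{So}.

\bigskip
\noindent{\bf Remarks.} (i) For a finite set $F$, the norm of $A(F)$ is unchanged when the ambient group is made discrete. Theorem 1.6 therefore gives $N_E(r)\ge e^{cr}$ for every closed set $E$ which is not Sidon in the discrete topology. This includes all countable non-Helson sets. So the sets of Theorem 2.3 must be Sidon sets in the discrete topology, and their failure to be Helson cannot be detected by discrete measures.

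(ii) By Lemma 0.1, the order of growth in Theorem 2.3 cannot be improved. We do not know whether there is a non-Helson set $E$ such that every Lipschitz function operates on $A(E)$.

\renewcommand{\refname}{\centerline{\normalsize\bf References}}
\begin{thebibliography}{99}

\bibitem{ACCN} AIZENMAN, M.; CHAYES, J.T.; CHAYES, L.; NEWMAN, C.M., The phase boundary in dilute and random Ising and Potts ferromagnets, {\sl J. Phys. A}, 20 (1987) L313--L318.

\bibitem{BKS} BENJAMINI, I.; KALAI, G.; SCHRAMM, O., Noise sensitivity of Boolean functions and applications to percolation, {\sl Publ. Math. IH\'ES}, 90 (1999) 5--43.

\bibitem{Bo} BOURGAIN, J., On the dichotomy problem for tensor algebras, {\sl Trans. Amer. Math. Soc.}, 293 (1986) 793--798.

\bibitem{Ch} CHANG, M.-C., A polynomial bound in Freiman's theorem, {\sl Duke Math. J.}, 113 (2002) 399--419.

\bibitem{Co} COLE, B., {\sl One point parts and the peak point conjecture}, Ph.D. dissertation, Yale Univ., 1968.

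\bibitem{Dr} DRURY, S.W., Sur les ensembles de Sidon, {\sl C. R. Acad. Sci. Paris S\'er. A}, 271 (1970) 162--163.

\bibitem{ES} EVANS, W.S.; SCHULMAN, L.J., Signal propagation and noisy circuits, {\sl IEEE Trans. Inform. Theory}, 45 (1999) 2367--2373.

\bibitem{FKS} FEINSTEIN, J.F.; KANIUTH, E.; SOMERSET, D.W.B., Spectral synthesis and topologies on ideal spaces for Banach $^*$-algebras, {\sl J. Funct. Anal.}, 196 (2002) 19--39.

\bibitem{FS} FEINSTEIN, J.F.; SOMERSET, D.W.B., A note on ideal spaces of Banach algebras, {\sl Bull. London Math. Soc.}, 30 (1998) 611--617.

\bibitem{FS2} FEINSTEIN, J.F.; SOMERSET, D.W.B., Spectral synthesis for Banach algebras, II, arXiv:math/9909149.

\bibitem{Gi} GINIBRE, J., General formulation of Griffiths' inequalities, {\sl Comm. Math. Phys.}, 16 (1970) 310--328.

\bibitem{GM} GRAHAM, C.C.; McGEHEE, O.C., {\sl Essays in Commutative Harmonic Analysis}, Springer, New York, 1979.

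\bibitem{HKKR} HELSON, H.; KAHANE, J.-P.; KATZNELSON, Y.; RUDIN, W., The functions which operate on Fourier transforms, {\sl Acta Math.}, 102 (1959) 135--157.

\bibitem{JKZ} JABER, M.; KUMAR, V.M.; ZUCKERMAN, D., Linear hashing is optimal, {\sl Proc. 57th ACM Symposium on Theory of Computing}, 2025.

\bibitem{Ka} KAHANE, J.-P., {\sl S\'eries de Fourier absolument convergentes}, Springer, Berlin, 1970.

\bibitem{KM} KATZNELSON, Y.; MALLIAVIN, P., V\'erification statistique de la conjecture de la dichotomie sur une classe d'alg\`ebres de restriction, {\sl C. R. Acad. Sci. Paris S\'er. A}, 262 (1966) 490--492.

\bibitem{Kau} KAUFMAN, R., $M$-sets and distributions, {\sl Ast\'erisque}, 5 (1973) 225--230.

\bibitem{P1} PISIER, G., A remarkable homogeneous Banach algebra, {\sl Israel J. Math.}, 34 (1979) 38--44.

\bibitem{P2} PISIER, G., Arithmetic characterizations of Sidon sets, {\sl Bull. Amer. Math. Soc. (N.S.)}, 8 (1983) 87--89.

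\bibitem{P3} PISIER, G., Conditions d'entropie et caract\'erisations arithm\'etiques des ensembles de Sidon, {\sl Topics in Modern Harmonic Analysis (Turin/Milan, 1982)}, 911--944, Ist. Naz. Alta Mat., Rome, 1983.

\bibitem{Ru} RUDIN, W., {\sl Fourier Analysis on Groups}, Interscience, New York, 1962.

\bibitem{So} SOMERSET, D.W.B., Ideal spaces of Banach algebras, {\sl Proc. London Math. Soc.}, (3) 78 (1999) 369--400.

\bibitem{Za} ZAFRAN, M., The dichotomy problem for homogeneous Banach algebras, {\sl Ann. of Math.}, (2) 108 (1978) 97--105.

\end{thebibliography}

\end{document}
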